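\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand\R{\mathbf{R}}
\newcommand\Z{\mathbf{Z}}
\newcommand\F{\mathbf{F}}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\Vol}{Vol}
\newcommand\head[1]{\bigskip\noindent{\bf #1 }}

\title{Isometries of universal covers and relatively hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

This paper bounds the amount of symmetry that the universal cover
$\widetilde M$ of a closed, aspherical Riemannian manifold $M$ can have,
as measured by the index $[\Isom(\widetilde M):\pi_1(M)]$. Farb and
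Weinberger \cite[Theorem 1.2]{FW} proved that if this index is infinite,
then $M$ is an orbibundle with locally homogeneous fibers. Under simple
conditions on $\pi_1(M)$ they deduced that $M$ is locally symmetric.
They conjectured that ``infinite'' can be weakened to ``large''.

\begin{conjecture}[{\cite[Conjecture 1.6]{FW}}]
\label{conj}
Let $M$ be a closed, aspherical Riemannian $n$-manifold, $n>1$, for which
one of the following holds:
\begin{enumerate}
\item[(a)] $\pi_1(M)$ is word-hyperbolic;
\item[(b)] every normal subgroup of $\pi_1(M)$ is finite or of finite index;
\item[(c)] no finite cover of $M$ is a nontrivial smooth product, and
$\pi_1(M)$ has no nontrivial normal abelian subgroup.
\end{enumerate}
Then there is a constant $C$, depending only on $\pi_1(M)$, such that $M$
is locally symmetric whenever $[\Isom(\widetilde M):\pi_1(M)]>C$.
\end{conjecture}

We prove case (a) in full, and case (c) for all relatively hyperbolic
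groups. We do not settle (b) or the remaining instances of (c). The proof
combines bounded cohomology, the structure theory of approximate groups,
Smith theory, and group actions on trees.

\subsection{Statement of the general theorem}

All manifolds are smooth. We call a group {\em relatively hyperbolic} if
it is hyperbolic relative to a finite family of proper subgroups. The
family may be empty, and nothing is assumed about its members.

\begin{theorem}
\label{main}
For each relatively hyperbolic group $\Gamma$ there is a constant $C$ such
that every closed, aspherical Riemannian $n$-manifold $M$, $n>1$, with
$\pi_1(M)\cong\Gamma$ satisfies exactly one of the following:
\begin{itemize}
\item $[\Isom(\widetilde M):\pi_1(M)]\leq C$.
\item $M$ is isometric to a negatively curved, locally symmetric manifold.
\end{itemize}
\end{theorem}

No condition is placed on the curvature, diameter or injectivity radius of
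the metric. The constant $C$ comes from a compactness argument and is not
explicit. Most of the work is group theory, and it also yields the
following.

\begin{theorem}
\label{algebraic}
Let $\Gamma$ be a relatively hyperbolic group which is the fundamental
group of a closed, aspherical manifold of dimension $n\geq3$. There is an
$\epsilon>0$ such that every group containing $\Gamma$ with finite index
$d$ has a finite subgroup of order at least $\epsilon d$.
\end{theorem}

Conjecture \ref{conj} was known for manifolds that admit a locally
symmetric metric \cite[Theorem 1.7]{FW} (see Avramidi \cite{Av} for the
noncompact case), and for piecewise locally symmetric manifolds by Nguyen
Phan \cite{NP}. Van Limbeek \cite{vL} proved it with a constant that
depends on bounds for the Ricci curvature, diameter and injectivity
radius. Daura Serrano \cite{Da} studied large finite groups acting on $M$
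itself, that is, the case where $\pi_1(M)$ is normal in the larger group.

On the group-theoretic side, the closest work is that of Lazarovich,
Krishna and Mj \cite{LKM}, building on \cite{La}. They bound the average
distortion of the commensurations of a rigid, residually finite hyperbolic
group. Our Proposition \ref{kernel} is a homological estimate in the same
spirit. It does not use their results and does not need residual
finiteness. The idea of deriving a Margulis lemma from approximate groups
is due to Breuillard, Green and Tao \cite{BGT}. Their lemma assumes a
packing bound for the metric, which is not available here.

\subsection{Applications}

The proofs of the following corollaries are given in \S\ref{isometries}.

\head{Negatively curved locally symmetric manifolds.}
The first is case (a) of Conjecture \ref{conj}. It sharpens
\cite[Corollary 1.4]{FW}.

\begin{corollary}
\label{corhyp}
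For each word-hyperbolic group $\Gamma$ there is a constant $C$ such that,
for every closed Riemannian $n$-manifold $M$, $n>1$, with
$\pi_1(M)\cong\Gamma$, the following are equivalent:
\begin{enumerate}
\item $M$ is aspherical and $[\Isom(\widetilde M):\pi_1(M)]>C$.
\item $M$ is negatively curved and locally symmetric.
\end{enumerate}
\end{corollary}

\head{Minimal orbifolds and finite group actions.}
The second is an analogue of the theorems of Hurwitz and
Kazhdan--Margulis, valid for all metrics at once.

\begin{corollary}
\label{cororb}
Let $M$ be a closed, aspherical $n$-manifold, $n>1$, with relatively
hyperbolic fundamental group. There is a constant $C$, depending only on
$\pi_1(M)$, with the following properties. For every metric on $M$, each
orbifold Riemannian covered by $M$ has volume at least $\Vol(M)/C$. Every
finite group of diffeomorphisms of $M$ has order at most $C$.
\end{corollary}

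\section{Finding the kernel}
\label{seckernel}

In this section we attach to each finite index overgroup of $\Gamma$ a
function, the {\em kernel}, whose size is controlled independently of the
index. We fix the following notation.

\medskip
\noindent $M$ = a closed, oriented, aspherical manifold of dimension $n\geq3$

\noindent $X$ = the universal cover of $M$

\noindent $\Gamma=\pi_1(M)$, assumed relatively hyperbolic

\noindent $\Lambda$ = an {\em overgroup}, i.e.\ a group containing $\Gamma$
with finite index $d$

\noindent $Y$ = a Cayley graph of $\Gamma$ if $\Gamma$ is word-hyperbolic,
and otherwise the cusped space \cite{GM} of a peripheral structure chosen
in \S\ref{relative}

\medskip
The space $Y$ is proper and Gromov hyperbolic, and the torsion-free,
one-ended group $\Gamma$ acts on it properly. A subgroup is
{\em nonelementary} if its limit set in $\partial Y$ has more than two
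points. Such a subgroup contains a nonabelian free group and preserves no
nonzero finite signed measure on $\partial Y$. In particular it has no
finite orbit there.

Homology has real coefficients unless stated otherwise. We call $\Lambda$
{\em oriented} if the transfer $H_n(\Lambda)\to H_n(\Gamma)$ is onto.
Assuming that $M$ and $\Lambda$ are oriented costs only a factor of two.
Indeed, in general let $\Gamma^+$ be the orientation subgroup, and let
$\Gamma_0\leq\Gamma^+$ be normal of finite index in $\Lambda$. The kernel
$\Lambda^+$ of the action of $\Lambda$ on $H_n(\Gamma_0;\Z)=\Z$ is an
oriented overgroup of $\Gamma^+$ of index at least $d/2$. If $\Lambda$
acts on $X$, then $\Lambda^+$ is its orientation-preserving subgroup.

We write convolution in $\ell^1(\Lambda)$ as a product and identify group
elements with point masses. Thus $(fs)(\lambda)=f(\lambda s^{-1})$ and
$(tf)(\lambda)=f(t^{-1}\lambda)$. Put
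$$\|f\|_*=\max_{\lambda\in\Lambda}\sum_{\gamma\in\Gamma}|f(\lambda\gamma)|.$$
Then
\begin{equation}
\label{norms}
\|f\|_\infty\leq\|f\|_*,\qquad \|f\|_1\leq d\,\|f\|_*,\qquad
\|fg\|_*\leq d\,\|f\|_*\|g\|_*.
\end{equation}

\begin{proposition}
\label{kernel}
There are a constant $K$ and nonelementary subgroups $H_1,\dots,H_m$ of
$\Gamma$, with finite generating sets $S_1,\dots,S_m$ and with
$\cd_{\F_p}H_j\geq n-1$ for all primes $p$, such that the following holds.
Every oriented overgroup $\Lambda$ carries functions $w_{jk}$ and
$u^{jk}_{s,t}$, for $1\leq j,k\leq m$, $s\in S_k$ and $t\in S_j$, satisfying:
\begin{enumerate}
\item[\rm(K1)] $\sum_j\sum_{\gamma\in\Gamma}w_{jk}(\gamma\lambda)=1$ for all
$k$ and all $\lambda\in\Lambda$.
\item[\rm(K2)] The $\|\cdot\|_*$-norms of all these functions have sum at
most $K$.
\item[\rm(K3)] $w_{jk}(s-1)=\sum_{t\in S_j}(t-1)u^{jk}_{s,t}$ for all
$s\in S_k$.
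\end{enumerate}
\end{proposition}

In this section we prove Proposition \ref{kernel} for word-hyperbolic
$\Gamma$, with $m=1$, $H_1=\Gamma$, and $S_1=S$ any finite generating set.
The general case is in \S\ref{relative}. Informally, $w(\lambda)$ is the
signed volume in which a straightened fundamental domain, moved by
$\lambda^{-1}$, meets a fixed one.

\head{A bounded orientation class.}
For a free $\Gamma$-set $E$, let $C_q(E)=\R[E^{q+1}]$ be the standard free
resolution of $\R$. An equivariant cochain $\hat c$ with values in
$\ell^1(\Gamma)$ is determined by the real cochain
$c(\sigma)=\hat c(\sigma)(1)$, since
$\hat c(\sigma)(\gamma)=c(\gamma^{-1}\sigma)$. We identify the two. So
{\em bounded} means that $\sup_\sigma\sum_\gamma|c(\gamma\sigma)|<\infty$.
Right multiplication by $s$ on the coefficients takes $c$ to the cochain
$c^s(\sigma)=c(s\sigma)$.

Let $\alpha\in H^n(\Gamma;\ell^1\Gamma)$ be the image of the generator of
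$H^n(\Gamma;\R\Gamma)=H^n_c(X)$. Since $M$ is oriented, $\alpha$ is fixed
by right multiplication. Call $z\in C_n(E)$ a {\em fundamental cycle} if
its image in the coinvariants is a cycle representing $[M]$. If $c$
represents $\alpha$, then
\begin{equation}
\label{degree}
\sum_{\gamma\in\Gamma}c(\gamma z)=1.
\end{equation}

\begin{lemma}
\label{bounded}
There are a bounded cocycle $c$ representing $\alpha$ and bounded
$(n-1)$-cochains $b_s$, $s\in S$, with $c^s-c=\delta b_s$.
\end{lemma}

\begin{proof}
Let $V=\ell^1(\Gamma)$, and define $\iota:V\to V^S$ by
$\iota f=(f(s-1))_{s\in S}$. Since $S$ generates a nonamenable group,
$\|\iota f\|$ is bounded below by a positive multiple of $\|f\|$. Hence
$W=V^S/\iota V$ is a Banach space, on which $\Gamma$ acts isometrically on
the left.

Since $\iota_*\alpha=0$, the class $\alpha$ is the image of a class in
$H^{n-1}(\Gamma;W)$ under the connecting homomorphism. Mineyev \cite{Mi}
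proved that for a word-hyperbolic group, every class of degree at least
$2$ with coefficients in such a module has a bounded representative. Take
one, and lift its values on orbit representatives to get a bounded
equivariant cochain $(b_s)_{s\in S}$ with values in $V^S$. Its coboundary
is $\iota c$ for a cocycle $c$ representing $\alpha$. This cocycle is
bounded because $\iota$ is bounded below.
\end{proof}

\begin{proof}[Proof of Proposition \ref{kernel} for word-hyperbolic $\Gamma$]
Fix $c$ and $b_s$ on $E=\Gamma$, and fix a fundamental cycle
$z\in C_n(\Gamma)$. We can write
$$\partial z=\sum_{t\in S}(t-1)\tau_t$$
with $\tau_t\in C_{n-1}(\Gamma)$. Given $\Lambda$, choose a
$\Gamma$-equivariant retraction $\Lambda\to\Gamma$, and use it to pull $c$
and $b_s$ back to $C_*(\Lambda)$. This does not change their bounds. Define
\begin{equation}
\label{defw}
w(\lambda)=c(\lambda^{-1}z),\qquad u_{s,t}(\lambda)=b_s(\lambda^{-1}\tau_t).
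\end{equation}
Then (K2) holds, with $K$ depending only on those bounds and on the
$\ell^1$-norms of $z$ and the $\tau_t$. Next,
$$w(\lambda s^{-1})-w(\lambda)=b_s(\lambda^{-1}\partial z)
=\sum_t\big(u_{s,t}(t^{-1}\lambda)-u_{s,t}(\lambda)\big),$$
which is (K3).

For (K1), put $F_\lambda(\sigma)=\sum_{\gamma}c(\lambda^{-1}\gamma\sigma)$.
The sum converges absolutely, since $c$ is summable over each of the $d$
orbits of $\Gamma$ in $\Lambda\sigma$. So $F_\lambda$ is a
$\Gamma$-invariant real cocycle, and
$\sum_\gamma w(\gamma\lambda)=F_\lambda(z)$. As $\Lambda$ is oriented, $z$
is homologous in the $\Gamma$-coinvariants to the transfer
$\sum_{r\in\Gamma\backslash\Lambda}rz_0$ of a $\Lambda$-cycle $z_0$.
Therefore
\begin{equation}
\label{transfer}
F_\lambda(z)=\sum_{x\in\Lambda}c(\lambda^{-1}xz_0)=\sum_{x\in\Lambda}c(xz_0).
\end{equation}
This is independent of $\lambda$, and it equals $1$ at $\lambda=1$ by
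(\ref{degree}).
\end{proof}

\section{Finding a large finite subgroup (proof of Theorem \ref{algebraic})}
\label{finite}

From here until \S\ref{relative}, we use Proposition \ref{kernel} only
through its statement. The other main tool is the following combination of
the noncommutative Balog--Szemer\'edi--Gowers theorem of Tao
\cite[\S5]{Ta} with the structure theorem for approximate groups
\cite[Theorem 1.6]{BGT}.

\begin{theorem}[Tao; Breuillard--Green--Tao]
\label{bgt}
For each $\epsilon>0$ there is an $\epsilon'>0$ with the following
property. Let $A$ and $B$ be subsets of a group, each of size at most
$d/\epsilon$. Suppose that $xy=x'y'$ has at least $\epsilon d^3$ solutions
with $x,x'\in A$ and $y,y'\in B$. Then some left coset of a
finite-by-nilpotent subgroup contains at least $\epsilon'd$ points of $A$.
\end{theorem}

Let $\Lambda_i$ be oriented overgroups with indices $d_i\to\infty$, each
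equipped with a kernel. We usually omit the index $i$. Fix a nonprincipal
ultrafilter; all limits are taken along it. Let $\boldsymbol\Lambda$ be
the ultraproduct of the $\Lambda_i$. It contains $\Gamma$ diagonally.

A subset of $\boldsymbol\Lambda$ is {\em internal} if it is an
ultraproduct $A$ of subsets $A_i$. Put
$$\mu(A)=\lim|A_i|/d_i\in[0,\infty].$$
As in \cite{Hv,BGT}, we extend $\mu$ to the Loeb measure. It is countably
additive and invariant under translations and inversion. Every set of
positive measure contains an internal set of finite positive measure.

Suppose that $f_i$ are functions on $\Lambda_i$ with $\|f_i\|_\infty$ and
$\|f_i\|_1/d_i$ bounded. Their pointwise limit $\bar f$ is bounded and
integrable. For two such sequences,
\begin{equation}
\label{pairing}
\int\bar f(x)\bar g(x)\,d\mu(x)=\lim\frac1{d_i}\sum_xf_i(x)g_i(x),
\end{equation}
because the terms with $|f_i|\leq\eta$ contribute $O(\eta)$ to each side.

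Regard $w=(w_{jk})$ as a matrix over $\ell^1(\Lambda)$, and let
$$\kappa=d^{-2}\sum_j(w^3)_{j1}\big|_\Gamma\in\ell^1(\Gamma).$$
Let $\bar\kappa$ be its pointwise limit. Our first step is to show that no
net mass is lost in this limit. The argument is of the kind used for
properly proximal groups in \cite{BIP}.

\head{Claim I:} $\sum_{\gamma\in\Gamma}\bar\kappa(\gamma)=1$.

\begin{proof}
By (K1), $\sum_j\sum_{x\in\Lambda}w_{jk}(x)=d$ for each $k$. Using (K1)
once more,
$$\sum_j\sum_{\gamma\in\Gamma}(w^3)_{j1}(\gamma)
=\sum_k\sum_{x\in\Lambda}(w^2)_{k1}(x)=d^2.$$
So $\kappa$ has total mass $1$. By (K2) and (\ref{norms}),
$\|\kappa\|_1\leq K^3$. For $s\in S_1$, applying (K3) three times gives
$$(w^3)_{j1}(s-1)=\sum_{k,l}\ \sum_{t\in S_j,\,t'\in S_k,\,t''\in S_l}
(t-1)\,u^{jk}_{t',t}\,u^{kl}_{t'',t'}\,u^{l1}_{s,t''}.$$
Restriction to $\Gamma$ commutes with multiplication by elements of
$\Gamma$ on either side. Hence
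\begin{equation}
\label{kappa}
\kappa(s-1)=\sum_t(t-1)U_{s,t},\qquad\|U_{s,t}\|_1\leq K^3,
\end{equation}
where $t$ ranges over $\bigcup_jS_j$ and $U_{s,t}\in\ell^1(\Gamma)$.

Fix a vertex $o\in Y$. To $f\in\ell^1(\Gamma)$ associate the measure
$f^\sharp=\sum f(\gamma)\delta_{\gamma^{-1}o}$ on the compact space
$\overline Y=Y\cup\partial Y$. Then $(fs)^\sharp=s^{-1}f^\sharp$. The
weak-$*$ limit of $\kappa^\sharp$ is $\bar\kappa^\sharp+\beta$, where
$\beta$ is a finite signed measure on $\partial Y$.

For continuous $\phi$ on $\overline Y$ and $U=U_{s,t}$ we have
$$\int\phi\,d\big((t-1)U\big)^\sharp
=\sum_\gamma U(\gamma)\big(\phi(\gamma^{-1}t^{-1}o)-\phi(\gamma^{-1}o)\big).$$
The two points on the right are a fixed distance apart, so the bracket
tends to $0$ as $\gamma\to\infty$. Thus the limit of $((t-1)U)^\sharp$ is
$((t-1)\bar U)^\sharp$, which has no mass on $\partial Y$. Now
(\ref{kappa}) shows that $\beta$ is invariant under the nonelementary
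group $H_1$. Hence $\beta=0$, and $\bar\kappa$ has total mass $1$.
\end{proof}

Put
$$w_k=\sum_jw_{jk},\qquad v_k=d^{-1}(w^2)_{k1},\qquad
\Theta_k(x)=\sum_{\gamma\in\Gamma}\bar v_k(x^{-1}\gamma).$$
Since $\|v_k\|_*\leq K^2$, the function $\Theta_k$ is bounded. It is
invariant under left multiplication by $\Gamma$. By (\ref{pairing}),
$$\bar\kappa(\gamma)=\sum_k\int\bar w_k(x)\,\bar v_k(x^{-1}\gamma)\,d\mu(x).$$
Claim I and dominated convergence give
$\sum_k\int\bar w_k\Theta_k\,d\mu=1$. Fix $k$ for which this integral is
nonzero, and let $H=H_k$.

On the $\sigma$-algebra of measurable, left $\Gamma$-invariant sets,
consider the finite signed measure $E\mapsto\int_E\bar w_k\,d\mu$. Let
$\nu$ be its total variation on that $\sigma$-algebra. Then $\nu$ vanishes
on $\mu$-null sets, and
\begin{equation}
\label{charged}
\nu(\{\Theta_k\neq0\})>0.
\end{equation}
Call an internal subgroup $N$ {\em heavy} if $\nu(\Gamma aN)>0$ for some
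$a\in\boldsymbol\Lambda$. A heavy subgroup has $\mu(N)>0$.

\head{Claim II:} If $N$ is heavy and $g_1,g_2,\dots$ is an infinite
sequence in $H$, then $g_j^{-1}Ng_j\cap g_l^{-1}Ng_l$ is heavy for some
$j\neq l$.

\begin{proof}
Take the limit of (K3) and integrate it over a left $\Gamma$-invariant
set. Each term $(t-1)\bar u$ integrates to zero. So the signed measure,
and with it $\nu$, is invariant under right multiplication by $H$.

The sets $\Gamma aNg_j$ therefore have the same positive measure. Since
$\nu$ is finite, two of them meet in positive measure. Their intersection
is the union of the countably many sets $\Gamma(\gamma aNg_j\cap aNg_l)$,
$\gamma\in\Gamma$, so one of these has positive measure. The set in
parentheses is then a left coset of $g_j^{-1}Ng_j\cap g_l^{-1}Ng_l$.
\end{proof}

\head{Claim III:} There is a heavy subgroup $N$ with each $N_i$
finite-by-nilpotent.

\begin{proof}
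Let $\Omega_\eta=\{x:|\bar v_k(x^{-1})|>\eta\}$, a set of finite measure.
We first show that any internal $A\subseteq\Omega_\eta$ with $\mu(A)>0$
meets some coset $aN$ in positive measure, with $N$ as in the claim.

Let $\Phi=\sum_{j,l}|w_{jl}|$, so that $\|\Phi\|_*\leq K$. For almost all
$i$, every $x\in A_i$ satisfies
$$\sum_{yy'=x^{-1}}\Phi(y)\Phi(y')\geq\eta d.$$
Let $B=\{\Phi\geq\eta/4K\}$, which has at most $4K^2d/\eta$ elements. The
terms with $y\notin B$ or $y'\notin B$ contribute at most $\eta d/2$, and
every other term is at most $K^2$. So for each $x\in A_i$ there are at
least $\eta d/2K^2$ elements $y\in B$ with $xy\in B^{-1}$. By
Cauchy--Schwarz, the number of solutions of $xy=x'y'$ with $x,x'\in A_i$
and $y,y'\in B$ is at least
$$\frac1{|B|}\Big(\frac{|A_i|\,\eta d}{2K^2}\Big)^2.$$
This is at least a fixed positive multiple of $d^3$. Theorem \ref{bgt} now
provides the coset.

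Choose a countable union of such cosets that meets $\Omega_\eta$ in the
largest possible measure. By what we have just shown, it covers
$\Omega_\eta$ up to a null set. The set $\{\Theta_k\neq0\}$ lies in
$\bigcup_{r\geq1}\Gamma\Omega_{1/r}$. So it is covered, up to a null set,
by countably many sets $\Gamma aN$. By (\ref{charged}), one of them has
positive $\nu$-measure.
\end{proof}

\head{Claim IV:} There is a heavy subgroup $F$ with each $F_i$ finite.

\begin{proof}
Take $N$ from Claim III. The group $N_i\cap\Gamma$ contains no nonabelian
free group, so its limit set lies in a set
$\{\xi_i,\xi_i'\}\subset\partial Y$. Let $\xi,\xi'$ be the limits of these
points.

Since $H$ has no finite orbit in $\partial Y$, Neumann's lemma says that
any finite subset of $\partial Y$ can be moved off any other by an element
of $H$. So there are $g_1,g_2,\ldots\in H$ for which the sets
$g_j^{-1}\{\xi,\xi'\}$ are pairwise disjoint. By Claim II, some
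$F=g_j^{-1}Ng_j\cap g_l^{-1}Ng_l$ with $j\neq l$ is heavy.

For almost all $i$, the sets $g_j^{-1}\{\xi_i,\xi'_i\}$ and
$g_l^{-1}\{\xi_i,\xi'_i\}$ are disjoint. Then $F_i\cap\Gamma$ has empty
limit set, so it is finite and hence trivial. Thus $|F_i|\leq d_i$.
\end{proof}

\head{Finishing the proof.}
If Theorem \ref{algebraic} failed, there would be oriented overgroups
$\Lambda_i$ whose finite subgroups all have order at most $d_i/i$. Then
$d_i\to\infty$, and the heavy subgroup $F$ of Claim IV would have
$\mu(F)=0$. This is a contradiction. \qed

\section{Groups of isometries (proof of Theorem \ref{main})}
\label{isometries}

We first bound discrete groups of isometries, for all metrics including
the locally symmetric ones.

\begin{proposition}
\label{discrete}
For each relatively hyperbolic group $\Gamma$ there is a constant $C$ with
the following property. If $M$ is a closed, aspherical Riemannian
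$n$-manifold, $n>1$, with $\pi_1(M)=\Gamma$, and if $\Lambda$ is a
discrete subgroup of $\Isom(\widetilde M)$ containing $\Gamma$, then
$[\Lambda:\Gamma]\leq C$.
\end{proposition}

\begin{proof}
The index is finite because $M$ is compact. If $n=2$ then $\chi(M)<0$. A
closed $2$-orbifold of negative Euler characteristic has $\chi\leq-1/84$,
so $C=84|\chi(M)|$ works.

Let $n\geq3$, and suppose there are examples $(M_i,\Lambda_i)$ with
$d_i\to\infty$. We may assume that $M_i$ is oriented and that $\Lambda_i$
preserves the orientation of $X_i=\widetilde M_i$. Take $H$ and $F$ as in
\S\ref{finite}.

\head{An abelian subgroup.}
The group $F_i$ acts smoothly and effectively on $X_i\times\R^2$, which is
diffeomorphic to $\R^{n+2}$ by Stallings \cite{St}. Mundet i Riera
\cite{Mu} proved that the finite groups of diffeomorphisms of a given
acyclic manifold have abelian subgroups of uniformly bounded index. So
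$F_i$ has an abelian subgroup $A_i$ of index bounded in terms of $n$. A
coset of $F$ is a finite union of cosets of $A$, so $A$ is heavy. In
particular $0<\mu(A)\leq1$ and $|A_i|\to\infty$.

By Smith theory \cite[Chapter III]{Br}, a finite $p$-subgroup of
$\Lambda_i$ has a nonempty, $\F_p$-acyclic fixed set in $X_i$. It
therefore embeds in $\mathrm{O}(n)$. Hence $A_i$ is generated by at most
$n$ elements.

Let $H'$ be the set of $h\in H$ with $\mu(A\cap h^{-1}Ah)>0$. This
condition says that $A$ and $h^{-1}Ah$ are commensurable, so $H'$ is a
subgroup. It has finite index in $H$, since otherwise Claim II would fail
for a sequence of elements in distinct right cosets of $H'$. Choose a
finite generating set $S'$ of $H'$. There is an integer $e$ such that, for
almost all $i$ and all $h\in S'$, the index of $A_i\cap h^{-1}A_ih$ in
$A_i$ divides $e$. Writing $A_i^r$ for the subgroup of $r$-th powers, we get
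\begin{equation}
\label{powers}
hA_i^{e}h^{-1}\leq A_i\qquad(h\in S').
\end{equation}

\head{A normalized subgroup.}
Fix such an $i$ with $|A_i|>e^{n^2}$. Then $A_i^{e^n}$ is nontrivial. Let
$p$ be a prime dividing its order, and let $V_r$ be the subgroup of
elements of order dividing $p$ in $A_i^{e^r}$. We have
$V_0\supseteq\cdots\supseteq V_n$, and these are $\F_p$-vector spaces with
dimensions between $1$ and $n$. So $V_r=V_{r+1}$ for some $r$. By
(\ref{powers}), $hV_{r+1}h^{-1}\leq V_r$ for $h\in S'$. Thus $H'$
normalizes the nontrivial $p$-group $V=V_r$.

We conclude with a Smith theory argument that goes back to Borel. The
fixed set of $V$ in $X_i$ is an $\F_p$-acyclic submanifold. Its dimension
is at most $n-2$, because $V$ preserves orientation. The group $H'$ acts
on it freely and properly, so $\cd_{\F_p}H'\leq n-2$. But $H'$ has finite
index in $H$, so $\cd_{\F_p}H'=\cd_{\F_p}H\geq n-1$. This is a
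contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $\Isom(\widetilde M)$ is discrete, apply Proposition \ref{discrete}.
Suppose it is not.

Every infinite normal subgroup of a finite index subgroup of $\Gamma$ has
limit set $\partial Y$. It is therefore nonabelian and has trivial
centralizer. So $\Gamma$ has no nontrivial normal abelian subgroup, and no
finite cover of $M$ is a nontrivial product. By \cite[Theorem 1.3]{FW}, a
closed, aspherical manifold with these two properties and with
$\Isom(\widetilde M)$ nondiscrete is an irreducible, nonpositively curved,
locally symmetric manifold. Higher rank lattices are not relatively
hyperbolic \cite{BDM}, so $M$ is negatively curved.

The two alternatives exclude each other, since the index is infinite for a
locally symmetric metric.
\end{proof}

Corollary \ref{corhyp} follows from Theorem \ref{main} and the
Cartan--Hadamard theorem. The first assertion of Corollary \ref{cororb}
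restates Proposition \ref{discrete}. For the second, choose a metric
invariant under the finite group, and apply Proposition \ref{discrete} to
the group of all lifts of its elements.

\section{An extension to the relatively hyperbolic case}
\label{relative}

It remains to prove Proposition \ref{kernel} when $\Gamma$ is relatively
hyperbolic but not word-hyperbolic. There are two new difficulties.
Peripheral subgroups may coarsely separate $\Gamma$, and an overgroup need
not preserve the peripheral structure. We handle both by splitting
$\Gamma$ over subgroups that are parabolic in every structure.

\subsection{Peripheral structures}

A {\em structure} $\Delta$ is the set of all conjugates of a finite family
of infinite proper subgroups relative to which $\Gamma$ is hyperbolic. Its
members are finitely generated, undistorted and malnormal, and distinct
members intersect trivially. A subgroup is {\em $\Delta$-parabolic} if it
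lies in a member of $\Delta$. By malnormality, this holds as soon as it
holds for a finite index subgroup. We say that $\Delta'$ {\em refines}
$\Delta$ if its members are $\Delta$-parabolic. A subgroup is
{\em universally parabolic} if it is $\Delta$-parabolic for every $\Delta$.

\begin{lemma}
\label{structures}
\begin{enumerate}
\item There are structures $\Delta_1,\Delta_2,\dots$ with one-ended
members, each refining the one before, such that every structure is
refined by some $\Delta_i$.
\item If $D$ is universally parabolic and $\lambda$ lies in an overgroup
$\Lambda$, then $\lambda D\lambda^{-1}\cap\Gamma$ is universally parabolic.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the fact that a peripheral subgroup may be replaced by a family
relative to which it is hyperbolic \cite[Corollary 1.14]{DS}. An
undistorted subgroup is hyperbolic relative to its infinite intersections
with the members of any structure \cite[Theorems 1.5 and 9.1]{Hk}. So the
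nontrivial intersections of the members of two structures form a common
refinement. We may also replace each member by the one-ended factors of
its Grushko decomposition. There are only countably many structures, and
(1) follows.

For (2), fix a structure $\Delta$ and a finite index subgroup
$\Gamma_0\leq\Gamma$ that is normal in $\Lambda$. The structure that
$\Delta$ induces on $\Gamma_0$ has finitely many $\Lambda$-conjugates.
Intersecting them gives a $\Lambda$-invariant structure $\Delta_0$ on
$\Gamma_0$.

By uniqueness of the Bowditch boundary \cite{Bo}, the action of $\Gamma_0$
on the boundary of $(\Gamma_0,\Delta_0)$ extends to $\Gamma$. The extended
action is still geometrically finite, so the stabilizers of its parabolic
points form a structure on $\Gamma$ \cite{Ya}. As $D$ is parabolic for
this structure, $D\cap\Gamma_0$ is $\Delta_0$-parabolic. Hence so is
$\lambda(D\cap\Gamma_0)\lambda^{-1}$. This group is then
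$\Delta$-parabolic, and it has finite index in
$\lambda D\lambda^{-1}\cap\Gamma$.
\end{proof}

\subsection{Cutting the fundamental class along a tree}

Let $E\to\Xi$ be a surjection of $\Gamma$-sets, with $E$ free. Call a
simplex of $E$ {\em vertical} if all its vertices lie over one point of
$\Xi$. A cochain is {\em relative} if it vanishes on vertical simplices.
Let $\overline C_*(E)$ be the quotient of $C_*(E)$ by the span of the
vertical simplices. This is a complex of free modules. Its only homology
is the augmentation kernel $\R[\Xi]_0$, in degree one.

For a structure $\Delta$, let $E_\Delta\to\Delta$ consist of one copy of
$\Gamma$ over each conjugacy class. Relative cochains on $E_\Delta$
compute $H^*(\Gamma,\Delta;\,\cdot\,)$. A {\em lift for $\Delta$} is a
class in $H^n(\Gamma,\Delta;\R\Gamma)$ that maps to the generator of
$H^n(\Gamma;\R\Gamma)$. The group $\Gamma$ acts on lifts by right
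multiplication. A subgroup that fixes a lift for $\Delta$ also fixes one
for each refinement of $\Delta$, by pullback.

All trees below are cocompact $\Gamma$-trees without inversions. Let $T$
be one, with nonempty edge set $\Xi$, and let $E=\Gamma\times\Xi$. For a
vertex $v$, let $\Xi_v$ be the set of edges at $v$, and let
$E_v=\Gamma\times\Xi_v$. Since $T$ is a tree,
$\R[\Xi]_0=\bigoplus_v\R[\Xi_v]_0$. So the inclusion
$\bigoplus_v\overline C_*(E_v)\to\overline C_*(E)$ is an equivariant chain
homotopy equivalence.

It follows that a fundamental cycle $z$ is homologous, in the coinvariants
of $\overline C_*(E)$, to a sum $\sum_vz_v$. Here $v$ runs over orbit
representatives, $z_v\in C_n(E_v)$, and
\begin{equation}
\label{boundary}
\partial z_v=\sum_t(t-1)\tau_{v,t}+(\text{vertical simplices}).
\end{equation}
The elements $t$ form a finite subset of the stabilizer $\Gamma_v$. If
$\Gamma_v$ is finitely generated, this can be any finite generating set.

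\begin{lemma}
\label{elliptic}
Suppose that the edge stabilizers of $T$ are $\Delta$-parabolic. Then a
subgroup $G$ that fixes a lift for $\Delta$ fixes a vertex of $T$.
\end{lemma}

\begin{proof}
Choose an equivariant map $\Xi\to\Delta$ and cover it by a map
$E\to E_\Delta$. Let $c$ be the pullback of a cocycle representing the
lift. Define a function on the vertices of $T$ by
$$f(\gamma v)=\sum_{h\in\Gamma_v}c(\gamma hz_v).$$
It has finite support because $c$ takes values in $\R\Gamma$, and it has
total sum $1$ by (\ref{degree}). For $g\in G$ we have $c^g-c=\delta b$
with $b$ relative. So (\ref{boundary}) gives
$$f(g\gamma v)-f(\gamma v)=\sum_{h\in\Gamma_v}b(\gamma h\,\partial z_v)=0.$$
Thus $G$ has a finite orbit in $T$, and hence a fixed vertex.
\end{proof}

\subsection{The tree of one structure}

\begin{lemma}
\label{onetree}
Let $\Delta$ be a structure with one-ended members. There is a tree
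$T_\Delta$ in which every edge stabilizer is $\Delta$-parabolic and fixes
a lift for $\Delta$, and every vertex stabilizer is $\Delta$-parabolic or
fixes a lift for $\Delta$.
\end{lemma}

\begin{proof}
Let $Y$ be the cusped space of $\Delta$, built on a Cayley graph
$\mathcal G$. Identify each $a\in\Delta$ with its parabolic point, and let
$|a|\subset\mathcal G$ be the corresponding coset.

The boundary $\partial Y$ is connected because $\Gamma$ is one-ended. We
use its cut point tree, due to Bowditch and to Dasgupta--Hruska
\cite[Theorems 1.1 and 1.2]{DH}. The vertices are the cut points, which
are parabolic, and the {\em pieces}. A piece $B$ is a nondegenerate
continuum without cut points, and its stabilizer $\Gamma_B$ is relatively
hyperbolic with boundary $B$. Each edge joins a piece to a cut point. So
it suffices to show that each $\Gamma_B$ fixes a lift.

\head{A cochain model.}
Like $\Gamma$, each peripheral subgroup has a classifying space with
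finite $n$-skeleton \cite{Pa}. Map these spaces cellularly to $M$. On
universal covers we get an equivariant family of maps $X_a\to X$, indexed
by $a\in\Delta$. In degrees up to $n$, the cohomology
$H^q(\Gamma,\Delta;\R\Gamma)$ is computed by pairs $(c,(e_a))$. Here
$c\in C^q_c(X)$ and $e_a\in C^{q-1}_c(X_a)$, all but finitely many $e_a$
are zero, and
$$\delta(c,(e_a))=(\delta c,\,(c|_{X_a}-\delta e_a)).$$
Right multiplication corresponds to translation.

Assign to the vertices $x$ of $\mathcal G$ the translates $x^*$ of a
cocycle generating $H^n_c(X)$. These are all cohomologous. So we can
assign elements of $C_c^{n-1}(X)$ equivariantly to the edges, in such a
way that $\delta r^*=x^*-y^*$ for each path $r$ from $x$ to $y$. If $r$ is
a loop then $r^*$ is a coboundary, since $H_c^{n-1}(X)=0$. Choose $R$ so
that vertices and paths outside the $R$-neighborhood $N_a$ of $|a|$ in
$\mathcal G$ give cochains that vanish on $X_a$.

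\head{The side of $a$ that contains $B$.}
We claim that each $\xi\in\partial Y\setminus\{a\}$ has a neighborhood $U$
in $\overline Y$ such that $U\cap\Gamma$ lies in one component of
$\mathcal G\setminus N_a$.

The set $N_a$ accumulates only at $a$. The horoballs of $Y$ are locally
finite and uniformly quasiconvex, so only finitely many exceed any given
diameter in a metric on $\overline Y$. Hence $\xi$ has a neighborhood $U'$
that misses $N_a$ and misses every horoball meeting $N_a$, except possibly
a horoball centered at $\xi$. If $\xi$ is parabolic, then $|\xi|$ is
one-ended and $|\xi|\cap N_a$ is finite. So after shrinking $U'$, we may
assume that $U'\cap|\xi|$ lies in one component of $|\xi|\setminus N_a$.

Choose $U$ so that geodesics of $Y$ with endpoints in $U$ stay in $U'$.
Join two points of $U\cap\Gamma$ by a geodesic. Each excursion into a
horoball can be replaced by a path that stays in the corresponding coset
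and avoids $N_a$. This proves the claim.

Since $B\setminus\{a\}$ is connected, all its points determine the same
component $O_a$ of $\mathcal G\setminus N_a$. We have
$\gamma O_a=O_{\gamma a}$ for $\gamma\in\Gamma_B$.

Each vertex $x$ lies in $O_a$ for all but finitely many $a$. To see this,
take a loxodromic $g\in\Gamma_B$ and a $g$-periodic bi-infinite path
through $x$. Its two halves converge to nonparabolic points of $B$. If
$N_a$ misses either half, then $x\in O_a$. The sets $N_a$ that meet the
path fall into finitely many $\langle g\rangle$-orbits, and each meets it
in a finite set. So only finitely many of them meet both halves.

\head{The lift.}
Choose paths $r_a$ from $x$ to $O_a$, all but finitely many of them
constant. Then
$$\big(x^*,\,(r_a^*|_{X_a})\big)$$
is a cocycle representing a lift. Two choices of $r_a$ differ by a loop
and a path in $O_a$, so the class does not depend on these choices.

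It does not depend on $x$ either. Let $r$ be a path from $x'$ to $x$.
Prefixing $r$ to each $r_a$ changes the cocycle by $\delta(r^*,0)$. For all
but finitely many $a$ the path $r$ lies in $O_a$, and for these the
resulting path can be replaced by a constant one. The class thus depends
only on $B$, so it is fixed by $\Gamma_B$.
\end{proof}

\subsection{A tree for all structures}

\begin{lemma}
\label{alltree}
There are a structure $\Delta$ and a minimal tree $T$, possibly a point,
with universally parabolic edge stabilizers and finitely generated vertex
stabilizers, such that the following holds. Each vertex stabilizer that is
not universally parabolic is not $\Delta$-parabolic, and it fixes a lift
for $\Delta$.
\end{lemma}

\begin{proof}
Take $\Delta_i$ from Lemma \ref{structures}, and let $T_i$ be a minimal
subtree of $T_{\Delta_i}$. We use two results from \cite[Propositions 2.2
and 2.17]{GL}.
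\begin{itemize}
\item If the edge stabilizers of a tree $T'$ fix vertices of $T''$, then
$T'$ has a refinement that maps equivariantly to $T''$. Each edge
stabilizer of the refinement fixes an edge of $T'$ or of $T''$.
\item (Dunwoody accessibility.) Given an infinite sequence of successive
refinements of trees for a finitely presented group, there is a tree with
finitely generated edge and vertex stabilizers that maps equivariantly to
all of them.
\end{itemize}

Starting from $\widehat T_1=T_1$, we construct successive refinements
$\widehat T_i$. The tree $\widehat T_i$ will map to $T_i$, and each of its
edge stabilizers will fix an edge of some $T_j$ with $j\leq i$. Such a
stabilizer fixes a lift for $\Delta_j$, and hence one for $\Delta_{i+1}$.
By Lemma \ref{elliptic} it fixes a vertex of $T_{i+1}$. So the first
result produces $\widehat T_{i+1}$.

The second result gives a minimal tree $\widehat T$ with finitely
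generated stabilizers that maps to every $T_i$. Let $T$ be obtained from
$\widehat T$ by collapsing the edges whose stabilizers are not universally
parabolic. Its vertex stabilizers are finitely generated.

There are finitely many orbits of edges and vertices. So for large $i$,
every $\Delta_i$-parabolic stabilizer in $\widehat T$ or $T$ is
universally parabolic. The stabilizer of a collapsed edge then fixes no
edge of $T_i$, so the endpoints of that edge have the same image in $T_i$.
Thus every vertex stabilizer of $T$ fixes a vertex of $T_i$. By Lemma
\ref{onetree} we may take $\Delta=\Delta_i$.
\end{proof}

\subsection{The proof of Proposition \ref{kernel}}

Take $\Delta$ and $T$ from Lemma \ref{alltree}, and let $Y$ be the cusped
space of $\Delta$. Let $v_1,\dots,v_m$ represent the orbits of vertices
whose stabilizers are not universally parabolic. Put $H_j=\Gamma_{v_j}$,
and choose finite generating sets $S_j$.

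If $T$ is a point, then $H_1=\Gamma$. Otherwise $\Gamma$ splits
nontrivially over each edge stabilizer $D$. The vertex groups of this
splitting have infinite index, so they are fundamental groups of
noncompact aspherical $n$-manifolds and have $\cd_{\F_p}\leq n-1$. The
Mayer--Vietoris sequence then gives $\cd_{\F_p}D\geq n-1$. In both cases
$\cd_{\F_p}H_j\geq n-1\geq2$. So $H_j$ is neither cyclic nor
$\Delta$-parabolic, and hence it is nonelementary.

The relative form of Mineyev's theorem \cite{MY}, \cite[Theorem 1.1(a)]{Fr}
says that every class in $H^q(\Gamma,\Delta;W)$, $q\geq2$, has a bounded
relative representative on $E_\Delta$. Here $W$ is any normed space with
an isometric action. We can therefore repeat the proof of Lemma
\ref{bounded}, with $S_k$ in place of $S$ and with a lift fixed by $H_k$
in place of $\alpha$. We obtain bounded relative cochains $c_k$ and
$b_{k,s}$ on $E_\Delta$ such that $c_k$ is a cocycle satisfying
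(\ref{degree}) and
$$c_k^s-c_k=\delta b_{k,s}\qquad(s\in S_k).$$
If $T$ is a point, restrict these to a copy of $\Gamma$ in $E_\Delta$ and
finish as in \S\ref{seckernel}. So assume that $T$ has an edge. Fix $E$
and the chains $z_v$ and $\tau_{v,t}$ of (\ref{boundary}), using $S_j$ at
the vertex $v_j$.

Now let $\Lambda$ be an oriented overgroup. The free $\Lambda$-set
$E^\Lambda=\Lambda\times_\Gamma E$ contains $E$ and lies over
$\Lambda\times_\Gamma\Xi$. For $\lambda\in\Lambda$ and an edge $e$, the
group $\lambda\Gamma_e\lambda^{-1}\cap\Gamma$ is nontrivial. By Lemma
\ref{structures} it lies in a unique member $a(\lambda,e)$ of $\Delta$.
This defines a $\Gamma$-map $\Lambda\times_\Gamma\Xi\to\Delta$. Cover it
by a $\Gamma$-map $E^\Lambda\to E_\Delta$, and pull back $c_k$ and
$b_{k,s}$.

The pulled back cochains have the same bounds. They vanish on
$\lambda\sigma$ whenever $\sigma$ is a vertical simplex of $E$. If
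$\Gamma_v$ is universally parabolic, then $a(\lambda,e)$ is the same for
all edges $e$ at $v$, and so $c_k(\lambda z_v)=0$ for every $\lambda$.
Define
$$w_{jk}(\lambda)=c_k(\lambda^{-1}z_{v_j}),\qquad
u^{jk}_{s,t}(\lambda)=b_{k,s}(\lambda^{-1}\tau_{v_j,t}).$$
Properties (K2) and (K3) follow just as they did from (\ref{defw}), since
the vertical terms in (\ref{boundary}) contribute nothing.

Finally, the invariant cocycle
$F_\lambda(\sigma)=\sum_\gamma c_k(\lambda^{-1}\gamma\sigma)$ vanishes on
the vertical simplices of $E$. It also vanishes on $z_v$ when $\Gamma_v$
is universally parabolic. Hence
$$\sum_j\sum_{\gamma\in\Gamma}w_{jk}(\gamma\lambda)
=F_\lambda\Big(\sum_vz_v\Big)=F_\lambda(z).$$
The computation (\ref{transfer}), carried out in $C_*(E^\Lambda)$, shows
that $F_\lambda(z)=1$. This proves (K1), and in particular shows that
$m\geq1$. The proofs of Proposition \ref{kernel} and of Theorems
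\ref{main} and \ref{algebraic} are complete. \qed

\head{Remark.}
Summing the cocycle of Lemma \ref{bounded} over $\Gamma$ gives a bounded
representative of the real fundamental class, so $M$ has positive
simplicial volume. Our construction of the kernel therefore says nothing
about manifolds with vanishing simplicial volume, and the general case of
Conjecture \ref{conj} needs a further idea.

\end{document}
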